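\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Db}{\bar D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}

\title{Compactness of minimal surfaces with bounded index and min-max regularity in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

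\begin{abstract}
In a closed four-manifold with positive isotropic curvature we prove that limits of oriented minimal surfaces with bounded index and area are closed branched minimal surfaces, and that so are the two-dimensional min-max varifolds of Almgren and Pitts.
\end{abstract}

\section{Introduction}

The variational theory of minimal hypersurfaces rests on the estimates of Schoen-Simon \cite{SS} for stable hypersurfaces of bounded volume. Combined with the work of Pitts \cite{P}, they show that min-max varifolds are smooth in ambient dimensions three to seven. Sharp \cite{Sh} deduced from them that, in the same dimensions, a limit of embedded minimal hypersurfaces with bounded index and volume is smooth. In positive Ricci curvature this extends the compactness theorem of Choi-Schoen \cite{CS}. The possible degenerations are by now well understood \cite{BS,CKM,So}.

Much less is known in higher codimension. For surfaces, bounds on genus and area give compactness by the theory of harmonic maps \cite{SU}, and they bound the index \cite{EM}. Min-max methods for parametrised surfaces of bounded genus accordingly produce branched minimal surfaces, see \cite{R,PR,CZ,Ng}. The theory of Almgren-Pitts works with all cycles and gives no control on the genus. It produces a stationary integral varifold which is almost minimising in annuli, and the regularity of this varifold has remained open (see the introduction of \cite{Ng}). The same difficulty arises for limits of surfaces with bounded index and area. Branch points must be allowed in both problems, as they already occur for area minimisers \cite{Ch,DSS}.

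What is missing is a substitute for the Schoen-Simon estimates. Complex curves in $\C^2$ show that stability and an area bound control neither curvature nor genus. On the other hand, an oriented surface in $\R^4$ has two Gauss maps $J_\pm$, and Micallef \cite{Mi} proved that one of them is constant if the surface is complete, parabolic and stable. Li-Wu-Zhou \cite{LWZ} have recently removed the parabolicity; see also \cite{EFM}. One may therefore hope for an interior estimate on \emph{one} Gauss map of each connected piece of a stable surface. This does not follow from Micallef's theorem by blowing up. A blow-up limit may have multiplicity, and it forgets an unbounded number of small necks, some holomorphic for one orientation of $\R^4$ and some for the other.

Here we prove such an estimate in four-manifolds of positive isotropic curvature, and use it to solve both regularity problems there. This is the curvature condition which takes the place of positive Ricci curvature in the second variation of a surface \cite{MM,MW}. It holds for the round sphere, for pointwise strictly quarter-pinched metrics and for conformally flat metrics of positive scalar curvature. To our knowledge these are the first complete regularity theorems for either problem in which both the dimension and the codimension exceed one.

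The proof runs as follows. Necks of one orientation allow normal variations with holomorphic poles, and necks of the other allow antiholomorphic poles. By duality we replace the uncontrolled family of necks by a locally finite family of such poles, and we prove that poles of both kinds cannot occur on one stable connected surface. The spinor identity used in this last step, and the idea of multiplying a dual section by a linear function, come from \cite{LWZ}. Once one Gauss map is controlled, the twistor lifts of Eells-Salamon \cite{ES} are pseudoholomorphic curves of bounded area, whose limits are regular by \cite{DSS}.

It remains to remove isolated singularities and to glue successive replacements of a min-max varifold. We do both with a Carleman inequality. The removal follows the outline of Chang's argument \cite{Ch}, with a simple version of Almgren's centre manifold. As in \cite{BDF}, we build it by comparison with exact minimal graphs. For unique continuation of area minimisers see \cite{BD}.

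\section{Statement of results}

All metrics are smooth. A four-manifold $(N,g)$ has \emph{positive isotropic curvature} if
$$K_{13}+K_{14}+K_{23}+K_{24}-2R_{1234}>0$$
for every orthonormal frame. A \emph{branched minimal surface} in an open set $U$ is a proper, weakly conformal harmonic map $x:\Sigma\to U$ from a Riemann surface, non-constant on every component. A varifold is \emph{regular} in $U$ if near each point of $U$ it is the varifold of a branched minimal surface. A varifold which is regular in a closed manifold has the form $\sum_{i=1}^l m_i|S_i|$, where the $m_i$ are positive integers and the $S_i$ are closed, possibly non-orientable, branched minimal surfaces.

\begin{theorem}\label{compact}
Let $N^4$ be closed with positive isotropic curvature, and let $\Sigma_k$ be closed, oriented, immersed minimal surfaces in $N$ with
$$\operatorname{area}(\Sigma_k)\le\Lambda\qquad\text{and}\qquad \operatorname{index}(\Sigma_k)\le I.$$
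Then a subsequence converges in the varifold sense to $\sum_{i=1}^l m_i|S_i|$, where the $S_i$ are closed branched minimal surfaces.
\end{theorem}

Following \cite[3.1]{P}, a $2$-varifold $V$ is \emph{almost minimising} in an open set $U$ if it is a limit in $U$ of integral currents $T_i$, without boundary in $U$, for which there are $\eps_i\to0$ and $\delta_i>0$ with the following property. Suppose that $T_i=S_0,\dots,S_n$ differ by integral cycles supported in $U$, that consecutive terms have flat distance at most $\delta_i$, and that $\M(S_j)\le\M(T_i)+\delta_i$ for all $j$. Then $\M(S_n)\ge\M(T_i)-\eps_i$. Write $An(y,\sigma,r)=B_r(y)\setminus\bar B_\sigma(y)$. We call $V$ \emph{almost minimising in annuli} if every $y$ has some $r>0$ such that $V$ is almost minimising in $An(y,\sigma,r)$ for all $\sigma\in(0,r)$.

\begin{theorem}\label{minmax}
Let $N^4$ be closed with positive isotropic curvature. Every stationary $2$-varifold in $N$ which is almost minimising in annuli is regular.
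\end{theorem}

Pitts \cite[4.10]{P} proved that widths are realised by such varifolds. Hence:

\begin{cor}
Let $N^4$ be closed with positive isotropic curvature. The Almgren-Pitts width of every non-trivial homotopy class of families of integral $2$-cycles is $\sum m_i\operatorname{area}(S_i)$, where the $S_i$ are closed branched minimal surfaces and $\sum m_i|S_i|$ is a min-max varifold of the class.
\end{cor}

Both theorems come from two local results. For an oriented plane $T$ tangent to $N$, let $J_\pm(T)$ be the two orthogonal complex structures which rotate $T$ positively. They induce opposite orientations. In a coordinate chart we orthonormalise the coordinate frame and regard $J_\pm$ as points of the unit sphere $S^2$. A \emph{cap} is a closed disc of radius one in $S^2$.

A branched minimal surface is \emph{tame} in a coordinate ball $B$ if, on each component of $x^{-1}(B)$, at least one of $J_+,J_-$ takes values in a cap. A varifold is tame in $B$ if it is given there by a tame surface.

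\begin{theorem}\label{estimate}
Let $g$ be a metric of positive isotropic curvature on $\bar B_1\subset\R^4$ and let $\Lambda<\infty$. There are $\theta>0$ and a $C^\infty$ neighbourhood of $g$ such that the following holds for all metrics in this neighbourhood. If $\Sigma$ is an oriented, properly immersed, stable minimal surface in $B_r(y)\subset B_1$ with area at most $\Lambda r^2$, then $\Sigma$ is tame in $B_{\theta r}(y)$.
\end{theorem}

\begin{theorem}\label{removal}
Let $g$ be any metric near $0\in\R^4$. Suppose that a stationary $2$-varifold $V$ is tame in $B_{\theta|y|}(y)$ for some $\theta>0$ and all small $y\ne0$. Then $V$ is regular near $0$.
\end{theorem}

\begin{remark}
The curvature assumption enters only through Theorem \ref{estimate}. Our test sections need not be bounded in $L^2$, so the sign of the curvature term matters even after blowing up. We do not know whether Theorems \ref{compact} and \ref{minmax} hold for all metrics. Nor do we prove that the genus of $\Sigma_k$ is bounded in Theorem \ref{compact}.
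\end{remark}

\section{Supporting results}

We freely use monotonicity, the constancy theorem, Allard's theorems, and the Sobolev and mean value inequalities on minimal surfaces \cite{Si}. By the \emph{maximum principle} we mean that a strictly convex function has no local maximum on the support of a stationary varifold. By unique continuation, a regular varifold is uniquely a locally finite sum of irreducible surfaces, and its support is an embedded surface outside a closed $\mathcal H^2$-null set.

Let $\Sigma$ be an oriented minimal surface and $L$ its normal bundle, with $i=J_+$. In an oriented orthonormal frame put $D=\nabla_1-i\nabla_2$ and $\Db=\nabla_1+i\nabla_2$. Let $k_\pm$ be the constant multiple of $|\nabla J_\pm|^2$ for which $k_++k_-=\frac12|A|^2$. The mean of the second variations along $s$ and $is$ is, by \cite{MW},
\begin{equation}\label{Q}
Q(s)=\int|\Db s|^2-(2k_++\rho_+)|s|^2=\int|Ds|^2-(2k_-+\rho_-)|s|^2,
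\end{equation}
where $2\rho_\pm$ are isotropic curvatures. Reversing the ambient orientation exchanges $+$ with $-$ and $D$ with $\Db$. We usually state only one of two symmetric assertions.

The bundle $\mathcal Z$ of orthogonal complex structures carries the almost complex structure of Eells-Salamon \cite{ES}. Its fibres are holomorphic, and its other holomorphic curves are exactly the lifts $(x,J_\pm)$ of branched minimal surfaces. Let $\K\to\mathcal Z$ be the line bundle of $(2,0)$-forms with its natural connection, which makes its total space almost complex. Along $(x,J_+)$ we have $\K=K_\Sigma\otimes L^{-1}$, and for a holomorphic section $u$,
\begin{equation}\label{stokes}
d\big(u(dx,s)\big)=i\,u\,\Db s\;dA .
\end{equation}

By \cite{DSS}, every integral pseudoholomorphic $2$-cycle, and every locally area-minimising integral $2$-cycle, is locally a finite sum of branched discs with positive multiplicities, embedded away from isolated points. Pseudoholomorphic cycles with locally bounded mass, for smoothly converging structures, subconverge to such a cycle as currents, as varifolds and in the Hausdorff sense \cite{DW}.

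\begin{lemma}\label{lifts}
Let $g_k\to g$ smoothly on a ball $B$. Let $\Sigma_k$ be branched $g_k$-minimal surfaces in $B$ of bounded area, on each of which $J_+$ lies in a cap. Let $u_k$ be $n$-tuples, $n\ge0$, of holomorphic sections of $\K$, bounded in $L^2$. Then the $u_k$ are locally uniformly bounded, and the curves $(x,J_+,u_k)$ subconverge to a holomorphic cycle, on no branch of which $x$ is constant. In particular tameness is preserved under limits with bounded area.
\end{lemma}

\begin{proof}
A complex function $U$ of compact support has $\int|\nabla U|^2=\int|\Db U|^2$. Suppose that $|\Db U|\le C(|U|+\delta)$. Applying this identity to $\chi U^l$, with $\chi$ a cut-off, and iterating with the Sobolev inequality gives the interior estimate
\begin{equation}\label{moser}
\sup|U|+\|\nabla U\|_{L^2}\le C(\|U\|_{L^2}+\delta).
\end{equation}
The estimate applies to an affine coordinate of $J_+$, and to the coefficients of $u_k$ in a frame of $\K$ which is holomorphic along the fibres of $\mathcal Z$. So the curves have locally bounded area. A limit branch with $x$ constant would be a closed holomorphic curve in the product of a cap and $\C^n$, which is impossible.
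\end{proof}

Near a smooth oriented surface $M$, let $\pi$ be the nearest point projection and $w$ the normal displacement. Transport an oriented plane $T$ to $M$ along the normal geodesic. Split an oriented orthonormal basis of it as $e_i=h_i+v_i$, with $h_i$ tangent and $v_i$ normal to $M$. Put $|v|^2=|v_1|^2+|v_2|^2$ and $j=\vol_M(h_1,h_2)$. Let $a_\pm$ be the angle between $J_\pm(T)$ and $J_\pm(TM)$, and let $\vartheta=\min(a_+,a_-)$. As $a_\pm$ are the sum and difference of the principal angles,
\begin{equation}\label{angles}
|v|^2=1-\cos a_+\cos a_-,\qquad 2(1-j)-|v|^2=(1-\cos a_+)(1-\cos a_-).
\end{equation}
If $M$ is minimal, then on any minimal surface close to it
\begin{equation}\label{subh}
\Delta|w|^2\ge|v|^2-C|w|^2 .
\end{equation}

\begin{lemma}\label{linear}
Let $g$ be close to the Euclidean metric on $B_2$, and let $M$ be a minimal graph close to $\C\times\{0\}$. Let $\Sigma$ be tame in $B_2$, of bounded area, and within a small distance $\delta$ of $M$. Then its components can be oriented so that
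$$\int_{B_1}(1-j)\le C\delta^2,\qquad \sup_{B_1}\vartheta\le C\delta .$$
Suppose that along a sequence $g$ and $M$ converge smoothly to the flat ones and $\delta\to0$. Then the graphs of $w/\delta$ subconverge, as currents and in the Hausdorff sense, to a multivalued function $u(z)$. Near each $z_0$ it is a finite union of harmonic functions of roots $(z-z_0)^{1/m}$. Each component of $\Sigma$ gives a limit on which $u_{\bar z}$ or $u_z$ is locally bounded. Its connected subsets converge into connected subsets of the graph of $(u,u_{\bar z})$ or $(u,u_z)$ respectively.
\end{lemma}

\begin{proof}
By \eqref{subh}, $\int|v|^2\le C\delta^2$ in the interior. Consider a component on which $J_+$ lies in a cap. By \eqref{angles}, $J_+$ is $C\delta$-close in $L^2$ to $\{\pm J_+(TM)\}$. A cap is close to at most one of these points, and we orient the component so that this is $J_+(TM)$.

Choose complex coordinates $(z,w,b)$ on $\mathcal Z$, with $b$ affine on the fibres, such that the lift of $M$ is $\{w=b=0\}$ and the almost complex structure is standard along it. Then $|\Db b|\le C(|b|+|w|)$ on $\Sigma$. Now \eqref{moser} gives $|b|+\|\nabla b\|_{L^2}\le C\delta$, and the first assertion follows from \eqref{angles}.

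In the coordinates $(z,w/\delta,b/\delta)$ the curves have bounded area and the almost complex structures converge smoothly, as in \cite{DW}. In the limit $z$ and $b$ are holomorphic, and $u_{\bar z}$ is a non-zero constant times $\bar b$. As before, $z$ is constant on no branch.
\end{proof}

A graph with small mean curvature is correspondingly close to a minimal graph, by the implicit function theorem. We use this without comment.

We next describe the objects which arise when we blow up. A \emph{signed surface} is a branched minimal surface $x:\cS\to\R^4$ of quadratic area growth, with a sign attached to each branch point, and with at most one node of each sign. Here a positive (negative) \emph{node} is a pair of distinct points at which $x$ and $J_+$ (respectively $J_-$) agree. Branch points and points of nodes are called \emph{marked}, and no point carries both signs.

A compactly supported section $s$ of $L$ is \emph{admissible} if it is smooth away from the marked points and satisfies the following conditions, together with the symmetric ones at negative points.
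\begin{itemize}
\item Let $\zeta$ be a holomorphic coordinate at a positive point $p$, where $x-x(p)$ vanishes to order $m$. Then $\Db s\in L^2$ near $p$ and $\zeta^ns$ is smooth, where $n=m$ at a node and $n=m-1$ otherwise.
\item At a positive node, the two residues of $u(dx,s)$ add up to zero for $u$ in the common fibre of $\K$.
\end{itemize}
Choose a function $\psi$ equal to $1$ near positive points and $0$ near negative points, and set
$$Q(s)=\int\psi\big(|\Db s|^2-2k_+|s|^2\big)+(1-\psi)\big(|Ds|^2-2k_-|s|^2\big)-2\int d\psi\wedge\langle is,\nabla s\rangle .$$
This lies in $[-\infty,\infty)$, does not depend on $\psi$, and agrees with \eqref{Q} for smooth $s$. A component of $\cS$ is \emph{positive} if it contains a positive point or if $k_-\not\equiv0$ on it. \emph{Negative} components are defined symmetrically.

\begin{prop}\label{liouville}
If $Q(s)\ge0$ for all admissible sections on a signed surface, then no component is both positive and negative.
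\end{prop}

Our last tool is a pointwise Carleman inequality. Let $f$ be a function without critical points on a smooth oriented surface $M$. Put $r=|\nabla f|^{-1}$ and assume that $\lambda=r^2\Delta_Mf>0$. Assume also that, after dilating by $1/r$ about any point, $g$, $M$ and $f$ have bounded derivatives up to order six on a ball of fixed size, and
$$|A_M|^2+|\nabla A_M|^2+|Rm|+|\nabla Rm|\le C\lambda .$$
Write $W=|w|/r$ and $h=r|H_M|+r^2|\nabla H_M|$. For $\tau>0$ let
\begin{gather*}
X=\frac{e^{2\tau f}\nabla f}{\tau|\nabla f|^2},\qquad X'=\tau e^{2\tau f}\nabla f,\\
Y=\tfrac12e^{2\tau f}\nabla|w|^2-X^{\rm hor},\qquad \omega=\pi^*\iota_X\vol_M+|w|^2\pi^*\iota_{X'}\vol_M .
\end{gather*}
Here $X^{\rm hor}$ is the horizontal lift to the normal bundle, and functions on $M$ are extended by $\pi$.

\begin{lemma}\label{carleman}
Let $\tau$ be large and let $\chi:M\to[0,1]$ satisfy $|\nabla\chi|\le2\tau/r$. At every oriented plane $T$ with $W+\vartheta\le\lambda\tau^{-4}$,
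$$\dv_T(\chi Y)+d(\chi\omega)(T)\ge e^{2\tau f}\Big[\chi\big(c\tau\lambda W^2-CWh\big)-C\tau^2(W+|v|^2)\mathbf 1_{\{\nabla\chi\ne0\}}\Big].$$
\end{lemma}

Proposition \ref{liouville} and Lemma \ref{carleman} are proved in the appendices.

\section{Proof of Theorem \ref{estimate}}

Suppose that the theorem fails. For an immersed surface, the largest radius of a ball about $y$ in which it is tame is positive, and is $1$-Lipschitz in $y$. We make the usual point selection and dilate by $1/\eps_k\to\infty$. This gives stable oriented surfaces $\Sigma_k$ in balls $B_{R_k}$, $R_k\to\infty$, with bounded area ratios, such that:
\begin{itemize}
\item the metrics converge to a flat one, with $|Rm|\le C\eps_k^2$ and $\rho_\pm\ge c\eps_k^2$;
\item $\Sigma_k$ is tame in every unit ball;
\item on some component $\Omega_k$ of $x^{-1}(B_3)$, neither $J_+$ nor $J_-$ lies in a cap.
\end{itemize}
To avoid repeated subsequences, we take all limits in this section along a fixed free ultrafilter.

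Let $\Sigma_k(p,r)$ be the component of $x^{-1}(B_r(x(p)))$ through $p$. Let $d_k(p,q)$ be the infimum of $\operatorname{diam}x(\gamma)$ over paths $\gamma$ from $p$ to $q$, truncated at $1$. Each $\Sigma_k(p,r)$ has area at least $cr^2$. Hence $(\Sigma_k,d_k)$ converges over bounded sets, in the Gromov-Hausdorff sense, to a space $\X$ with a proper finite-to-one map $x:\X\to\R^4$. Let $\X^0$ be the open set near which the curvature of $\Sigma_k$ stays bounded. It is a minimal surface, and there the convergence is smooth.

Let $F_k^\pm$ be the set of $p$ for which $J_\pm$ maps $\Sigma_k(p,1)$ into a cap, so that $F_k^+\cup F_k^-=\Sigma_k$. The functions $\psi_k=\min\{1,4d_k(\cdot,F_k^-)\}$ converge to a function $\psi$ on $\X$. On $\Sigma_k(p,\frac12)$, the map $J_+$ lies in a cap if $\psi_k(p)>0$, and $J_-$ does if $\psi_k(p)<1$.

\paragraph{Claim 1: $J_+$ is equicontinuous where $\psi>0$, and $\{0<\psi<1\}\subset\X^0$.}
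Let $p_k\to p$ with $\psi(p)>0$. Let $u_k$ be a tuple of holomorphic sections of $\K$ near $p_k$, bounded in $L^2$, and put $\Phi_k=(x,J_+,u_k)$. By Lemma \ref{lifts}, $\Phi_k(\Sigma_k(p_k,r))$ converges to a holomorphic cycle with finitely many points over $x(p)$. By Hausdorff convergence and connectedness, the diameter of $\Phi_k(\Sigma_k(p_k,r'))$ is small when $r'$ is. So $\Phi_k$ converges to a continuous map $\Phi$ near $p$.

If $0<\psi(p)<1$, this applies to both Gauss maps. Then the tangent planes are nearly constant on $\Sigma_k(p_k,r')$, which is therefore a graph. This proves the claim.

As $r$ decreases, the germ of the limit cycle over $x(p)$ decreases, so it is eventually constant. We call it $\Gamma_p$. It is a finite sum of discs through $\Phi(p)$, and near $p$ it is made up of the germs $\Gamma_{p'}$. A disc is \emph{bent} if $J_+$ is not constant on it.

\paragraph{Claim 2: Near $p$, the part of $\X$ which produces the bent discs consists of $p$ and finitely many punctured discs in $\X^0$.}
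By \eqref{Q}, stability and the Hahn-Banach theorem, we can solve $\Db u=v$ in $\K$ on $\Sigma_k(p_k,r)$ with
\begin{equation}\label{solve}
\int|u|^2\le\int\frac{|v|^2}{2k_++c\eps_k^2}.
\end{equation}
The $(2,0)$-part of a radially parallel self-dual form is a section of $\K$ with $\Db=O(\eps_k^2)$. Choose two such sections, the first bounded away from zero on the cap, whose quotient $\beta$ is an affine coordinate of $J_+$. Correct them by \eqref{solve} to holomorphic sections $u^0,u^1$. By \eqref{moser}, $\beta_k=u^1/u^0$ is a holomorphic function, and $\beta_k-\beta\to0$ uniformly and in energy on smaller balls.

On a bent disc choose a small embedded piece, disjoint from the other branches, which $\beta$ maps bijectively to a disc $\Delta\subset\C$. The nearby part of $\Sigma_k$ is a branched cover of $\Delta$ under $\beta_k$, of a fixed degree $m$. Let $n_k-1$ be the number of critical values in $\frac12\Delta$.

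Take $4n_k$ disjoint discs of radius $cn_k^{-1/2}$ in $\frac12\Delta$. One of them, with centre $b$, contains no critical value and has the following further property: over it, in the coordinate $\beta_k$, the means of $|dx|^2$ and $|d(\beta_k-\beta)|^2$ are $O(1)$ and $o(1)$. Interior estimates give $|dx|\le C$ and $|d\beta|\ge c$ on the $m$ sheets over the disc of half the radius. So $k_+\ge c$ there.

On the $l$-th sheet put $\sigma=l\chi u^0/(\beta_k-b)$, where $\chi$ is a cut-off in this smaller disc, and extend $\sigma$ by zero. Away from the poles, $\int|\Db\sigma|^2\le Cn_k$. So \eqref{solve} gives $u$ with $\int|u|^2\le Cn_k$ such that
$$U_k=(\beta_k-b)(\sigma-u)/u^0$$
is holomorphic. By \eqref{moser} it is bounded by $C\sqrt{n_k}$, and over $b$ it takes the values $1,\dots,m$.

The discriminant of the $m$ values of $U_k$ is holomorphic on $\Delta$. It is at least one in modulus at $b$, is bounded by $Cn_k^{m^2}$, and vanishes at every critical value. Jensen's formula gives $n_k\le C+C\log n_k$. Thus $n_k$ and $U_k$ are bounded.

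Now add $U_ku^0$ to $\Phi_k$. All branches of the limit over the bent disc have multiplicity one. Allard's theorem, applied to the lifted curves, gives smooth convergence along them away from a discrete set. The claim follows.

\paragraph{Claim 3: The limit of $\Sigma_k$ is parametrised by a branched minimal surface $\cS$ on which limits of holomorphic sections are single-valued.}
We make this precise as we construct $\cS$. Let $E^+\subset\X^0$ be the open set near whose points $J_+$ is not constant. For a compact domain $G\subset E^+$, let $G_k\subset\Sigma_k$ converge smoothly to $G$, and put
$$W_k^+=\{\psi_k>\tfrac23\}\setminus G_k .$$
We may assume that the level $\{\psi=\frac23\}$ has measure zero. Let $\cO^+$ be the set of all limits of $L^2$-bounded holomorphic sections of $\K$ on $W_k^+$, for all $G$.

Choose a closed set $P^+$ with $\{\psi\ge0.9\}\subset P^+\subset\{\psi>0.8\}$ whose boundary is a real analytic curve. Put $K^+=P^+\setminus E^+$ and $\gamma=\partial P^+\setminus E^+$. Define the negative objects symmetrically, using $1-\psi$. Then $\X\setminus(K^+\cup K^-)\subset\X^0$. We keep this part, and replace $K^+$ as follows.

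Fix $p$ with $\psi(p)>\frac23$. Adding elements of $\cO^+$ to $\Phi$ can only split the unbent discs of $\Gamma_p$ or replace them by covers. Their total degree is fixed, so finitely many elements achieve the finest splitting. Every $u\in\cO^+$ is then single-valued and holomorphic on the resulting discs.

Glue all these discs, for all such $p$, by identifying points at which $x$ and all $u\in\cO^+$ have the same germs up to reparametrisation. This gives a Riemann surface $\mathcal Y$, which is Hausdorff by unique continuation. Let $\mu(y)$ be the total multiplicity of the germ $y\in\mathcal Y$ in the cycles $\Gamma_p$, $p\in P^+$. The map $x$ is proper on the support of $\mu$. A neighbourhood of $\gamma$ in $\X^0$ maps locally biholomorphically to $\mathcal Y$, and the boundary of the chain $\mu[\mathcal Y]$ is the image of $\gamma$.

Triangulate $\mathcal Y$ with this image in the one-skeleton, and take $\mu$ copies of each triangle. Attach one copy along each edge of $\gamma$, on the side of $P^+$. At every edge of the triangulation there then remain equally many free triangles on the two sides. We glue them in pairs in any way. The result is a surface with boundary $\gamma$ which maps to $\mathcal Y$, branching only at vertices. Let $\cS^+$ be this surface together with one centre for each punctured disc of Claim 2 at a point of $K^+$. Then
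$$\cS=\cS^+\cup\big(\X\setminus(K^+\cup K^-)\big)\cup\cS^-$$
is a Riemann surface, and $x:\cS\to\R^4$ is a branched minimal surface whose varifold is the limit of $\Sigma_k$.

Let $W^+\subset\cS$ be the union of $\cS^+$ and $\{\psi>\frac23\}\setminus(G\cup K^+)$. If $u=\lim u_k\in\cO^+$ comes from $W_k^+$, then $u$ is holomorphic on $W^+$. The convergence of the lifted cycles gives
\begin{equation}\label{fatou}
\|u\|_{L^2(W^+)}\le\lim\|u_k\|_{L^2(W_k^+)} .
\end{equation}
All branch points lie in $\cS^+\cup\cS^-$, and we give them the corresponding sign. A pair of distinct points of $\cS^+$ at which $x$, $J_+$ and every $u\in\cO^+$ agree is an \emph{available} positive node.

\paragraph{Claim 4: With any choice of at most one available node of each sign, $Q\ge0$ on the signed surface $\cS$.}
Let $s$ be admissible, and fix compact domains in $E^\pm$. Cut $s$ off to a section $\sigma$ which vanishes near $\cS^\pm$, with $s-\sigma$ compactly supported in $W^+\cup W^-$. As $\sigma$ is supported in $\X^0$, it is a smooth limit of sections $\sigma_k$ on $\Sigma_k$. By \eqref{stokes} and Weyl's lemma,
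$$\inf_{t\in C_c^\infty(W_k^+)}\|\Db(\sigma_k+t)\|_{L^2(W_k^+)}=\sup\Big|\int_{W_k^+}u_k\,\Db\sigma_k\Big|,$$
where $u_k$ ranges over the holomorphic sections of $\K$ on $W_k^+$ of norm at most one.

The right side converges to $|\int_{W^+}u\,\Db\sigma|$ for some $u\in\cO^+$. The form $u(dx,s-\sigma)$ is bounded except at the node, where its residues cancel. So $\int_{W^+}u\,\Db\sigma=\int_{W^+}u\,\Db s$, and by \eqref{fatou} the limit is at most $\|\Db s\|_{L^2(W^+)}$.

Take nearly optimal corrections $t_k^\pm$ in the disjoint sets $W_k^\pm$. We compute their effect with the first form of \eqref{Q} on $W_k^+$ and the second on $W_k^-$. There we discard the terms $-(2k_\pm+\rho_\pm)|\sigma_k+t_k^\pm|^2$, which are non-positive. This gives
$$0\le\lim Q(\sigma_k+t_k^++t_k^-)\le Q'(s),$$
where $Q'$ is $Q$ with the terms $-2k_\pm|s|^2$ omitted on $W^\pm$. Now let the compact domains exhaust $E^\pm$. Since $k_+=0$ on the unbent discs, $Q'(s)$ decreases to $Q(s)$. This proves the claim.

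\paragraph{Claim 5: One of $J_\pm$ converges uniformly to a constant on $\Omega_k$.}
Call two components of $\cS$ \emph{linked} if a chain of available nodes joins them. A node gives its sign to the components at both of its ends. By Claim 4 and Proposition \ref{liouville}, no component receives both signs from its curvature, its branch points and its available nodes. So in each linked class one sign is absent.

For $p\in K^+$ let $\cS(p)$ be the set of points of $\cS^+$ at which $x$, $J_+$ and all $u\in\cO^+$ take the same values as at $p$. It is not empty, and any two of its points form an available node. Argue likewise on $K^-$, and put $\cS(p)=\{p\}$ elsewhere. If $p'$ is near $p$, then by construction some point of $\cS(p')$ is near a point of $\cS(p)$. Thus the linked class of $\cS(p)$ is locally constant in $p$. It is therefore constant on the connected set $\Omega=\lim\Omega_k$. Suppose that the negative sign is absent from this class.

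Let $p\in\Omega\cap K^-$. Then $\cS(p)$ is a single unbranched point. If $p$ is interior to $P^-$, it follows that the projection of $\Gamma_p$ to $\R^4$ has density one, so $p\in\X^0$ by Allard's theorem. Hence every point of $\Omega$ lies in $\X^0$ or in $\{\psi>0\}$, and $J_+$ is equicontinuous along $\Omega$. Its limit is locally constant, because $k_+\equiv0$ on the class.

This proves the claim, which contradicts the choice of $\Omega_k$. \qed

\section{Proof of Theorems \ref{removal} and \ref{compact}}

\begin{proof}[Proof of Theorem \ref{removal}]
By Lemma \ref{lifts}, the oscillation of the controlled Gauss map is as small as we wish after decreasing $\theta$. So we may use normal coordinates. Let $\Sigma$ be the oriented double cover of the normalisation of $\spt V\setminus\{0\}$. Its area ratios are bounded, so its components are stationary across $0$.

For small $r$ the area ratios are within $\frac1{10}$ of their limit. By monotonicity, every component of $x^{-1}(B_r)$ which meets $B_{r/4}$ then accumulates at $0$, where it has density at least one. The number of such components is eventually constant, and we replace $\Sigma$ by one of them.

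It suffices to show that the end of $\Sigma$ at $0$ is an annulus. The bound on area ratios then makes it a conformal punctured disc, and $x$ extends smoothly by \cite{SU}.

Write $t=-\log|x|$, and let $\Sigma(p)$ be the component through $p$ over the ball of radius $\frac\theta{10}|x(p)|$ about $x(p)$. Lengths near $p$ are measured in units of $|x(p)|$. Any two points at a large level $t$ are joined in $\{t'\ge t-2\}$. By monotonicity we may join them by a chain of well overlapping pieces $\Sigma(p)$, with boundedly many in each unit interval of levels.

\paragraph{Claim 1: There are $\gamma\in(0,1)$ and orthogonal coordinates $(z,w)$ such that $|w|\le C|z|^{1+\gamma}$ on $\Sigma$.}
Let $e(p)$ be the infimum of $\sup_{\Sigma(p)}\operatorname{dist}(\cdot,P)$ over planes $P$ through $0$. Blow up along any sequence $p_j\to0$ and apply Lemma \ref{lifts}. The limit projects into a tangent cone, so its branches are lifts of planes through $0$. The lifts of distinct oriented planes are disjoint away from $0$, so $\Sigma(p_j)$ converges to a single oriented plane. Thus $e(p)\to0$, the optimal planes $P_p$ are naturally oriented, and
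$$|P_p-P_q|\le C(e(p)+e(q))$$
for overlapping pieces. Summing along chains, it is enough to prove that $e=O(e^{-\gamma t})$ for some $\gamma>0$.

Suppose not. Nearly maximising $e/(e^{-t/j}+\eps e^{2t/j})$ for very small $\eps$, we find points $p_j$ at arbitrarily large levels $t_j$ with
\begin{equation}\label{select}
e(p_j)\ge e^{-t_j/j},\qquad e(q)\le2e^{2|t(q)-t_j|/j}e(p_j)\quad\text{for all }q .
\end{equation}
Consider the component of $\{|t-t_j|<l\}$ through $p_j$. Its degree over $P_{p_j}$ is bounded and non-decreasing in $l$. After taking a subsequence, the limiting degree is independent of $l\ge l_0$. Hence its points at level $t_j+s$ are joined to $p_j$ by chains of length $C(1+|s|)$.

Divide the height of this component over $P_{p_j}$ by $e(p_j)$. Planes are minimal up to $O(e^{-2t})$. So Lemma \ref{linear} and \eqref{select} give a limit $u$ on $\C\setminus\{0\}$, with finitely many values, such that
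\begin{equation}\label{growth}
|u|\le C(1+|s|)e^{-(1+\alpha)s},\qquad z=e^{-s+i\phi}.
\end{equation}
Here $\alpha=0$, but we will need the next argument for all $\alpha\ge0$.

At a branch point one of $u_z,u_{\bar z}$ is bounded and the other has a pole of order less than one. So the sum of $u_z\overline{u_{\bar z}}$ over the sheets is holomorphic. Hence $\oint\sum(|u_s|^2-|u_\phi|^2)\,d\phi$ is constant. It is zero, because $u$ has finite energy near $0$. For $I(s)=\oint\sum|u|^2d\phi$ we obtain
$$I'=2\oint\sum\langle u,u_s\rangle,\qquad I''=4\oint\sum|u_s|^2 .$$
Thus $\log I$ is convex, unless $u=0$. By \eqref{growth}, $e^{2(1+\alpha)s}I$ is constant. Equality in the Cauchy-Schwarz inequality gives $u_s=-(1+\alpha)u$, so every sheet has the form
\begin{equation}\label{homog}
az^{1+\alpha}+b\bar z^{1+\alpha}.
\end{equation}

The coefficients are determined by $(u,u_{\bar z})$, or by $(u,u_z)$, at one point. By the last part of Lemma \ref{linear}, $\Sigma(p_j)$ converges to a single function \eqref{homog}. Tilting $P_{p_j}$ accordingly gives $e(p_j)=o(e(p_j))$, a contradiction.

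\medskip
The winding numbers of $z$ along loops in the end form a group $q\Z$, which is eventually constant because $q$ divides the degree. From now on we view $\Sigma$ over the $q$-fold cover of the punctured $z$-disc. For $y$ in this cover let $\Delta(y,\rho)$ be the disc of radius $\rho$, in units of $|y|$. Let $\delta(y,\rho)$ be the infimum, over minimal graphs of slope at most one on $\Delta(y,\rho)$, of the largest vertical distance from $\Sigma$ to the graph.

\paragraph{Claim 2: Local minimal graphs can be joined with a quadratic error.}
Let $\mu\ll\ell\le c$ be functions, each comparable to a constant on every disc $\Delta(y,\ell)$. Suppose that over each such disc $\Sigma$ lies within $\mu$ of a nearly flat minimal graph $\varphi_y$. We claim that there is a function $\varphi$ on the cover such that
\begin{equation}\label{centre}
|\nabla^i(\varphi-\varphi_y)|\le C_i\mu\ell^{-i}\ \text{ on }\Delta(y,\ell/4),\qquad|\nabla^iH_\varphi|\le C_i\mu^2\ell^{-3-i},
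\end{equation}
where $H_\varphi$ is the mean curvature of its graph.

Rescale so that $\ell=1$, and let $m$ be the degree of $\Sigma$ over the cover. Define a measure $\bar w$ by $\langle\bar w,\eta\rangle=\frac1m\int_\Sigma\eta(z)\cdot w\;dz_1\wedge dz_2$. Test stationarity with the vertical field $\eta(z)$, and expand the integrand about the graph of $\varphi_y$. The linear terms give the Jacobi operator $\mathcal L$ of $\varphi_y$, after Stokes' theorem. The remainder is $O(\mu^2\|\eta\|_{C^1})$ by Lemma \ref{linear}. Thus
$$|\langle\bar w-\varphi_y,\mathcal L\eta\rangle|\le C\mu^2\|\eta\|_{C^1}.$$

By duality, on a smaller disc there is $v_y=O(\mu)$ with $\mathcal Lv_y=0$ such that $\bar w-\varphi_y-v_y$ has mass $O(\mu^2)$. The functions $\varphi_y+v_y$ solve the minimal surface system up to $O(\mu^2)$. On overlaps they differ by $O(\mu^2)$ in $L^1$, and hence in every $C^i$. A partition of unity gives $\varphi$.

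\paragraph{Claim 3: For a small fixed $c$, $\delta(y,c)=O(e^{-at})$ for every $a$.}
Suppose that the supremum $\alpha$ of such $a$ is finite. By Claim 1 it is positive, and we may assume that $\gamma\le\alpha/2$. Claim 2 gives graphs $\varphi_j$ within $O(e^{-(\alpha-1/j)t})$ of $\Sigma$, with all derivatives $O(e^{-\gamma t})$. If $u$ is of the form \eqref{homog} and of size $O(e^{-(\alpha-1/j)t})$, then the graph of $\varphi_j+u$ has mean curvature $O(e^{-(\alpha-1/j+\gamma)t})$.

Let $e_j(p)$ be $e^{\alpha t}$ times the infimum of $\sup_{\Sigma(p)}|w-\varphi_j-u|$ over local functions $u$ of the form \eqref{homog}. Then $e_j=O(e^{t/j})$. We assert that $e_j=O(e^{-t/j})$ for some large $j$.

Otherwise choose $p_j$ as in \eqref{select}, and repeat the argument of Claim 1 with the optimal $\varphi_j+u$ in place of $P_{p_j}$. Its mean curvature is negligible if $t_j$ is large enough. The only new point is that $z^{1+\alpha}$ may fail to be single-valued on the component under consideration. We enlarge $l_0$ so that the group of winding numbers of this component is also stable. If $z^{1+\alpha}$ is not single-valued, then continuing $u$ around a closed chain of bounded length shows that its coefficients are $O(e_j(p_j))$. In that case we use $u=0$ instead. Either way we obtain \eqref{growth}, and the same contradiction.

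So the optimal coefficients converge exponentially along chains. Suppose that their limit is not zero. Continuation around a loop of bounded non-zero winding number shows that the limit function $u$ has finitely many branches. Exactly one of them approximates $w-\varphi_j$ on each $\Sigma(p)$. Thus $u$ is single-valued on $\Sigma$, and hence on the $q$-fold cover.

Whether or not $u$ vanishes, $\varphi_j+u$ is a graph whose mean curvature and distance to $\Sigma$ are $O(e^{-(\alpha+1/j)t})$. This contradicts the definition of $\alpha$.

\paragraph{Claim 4: Near $0$, $\Sigma$ is a smooth graph over the $q$-fold cover.}
From now on let $t=-\log|z|+|z|^{\gamma/2}$. Call $(y,\rho)$ \emph{bad} if $\rho\le e^{-t(y)}$ and $\delta(y,\rho)\ge\rho^{20}$. Set
$$\ell(t)=\sup_{(y,\rho)\text{ bad}}\Big(\rho-\tfrac1{10}\big(t-t(y)\big)_+\Big)_+ .$$
This function is non-increasing and $\frac1{10}$-Lipschitz. By Claim 3 it decays faster than any exponential.

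If $\ell$ vanishes at some level, then beyond it the image of $\Sigma$ has one point over each $y$. As $\Sigma$ is an oriented normalisation, its degree is one, and the claim follows from Lemma \ref{linear} and Allard's theorem. So suppose that $\ell>0$ everywhere.

For $2\ell\le\rho\le e^{-t}$ there are minimal graphs within $\rho^{20}$ of $\Sigma$ over $\Delta(y,\rho)$. Compare them at consecutive dyadic scales, and use Claim 3 at the largest scale. This shows that their derivatives up to order eight are $O(e^{-\gamma t})$. Claim 2 now gives a graph $M$ with the same bounds.

On $M$ the function $f=t$ satisfies the assumptions of Lemma \ref{carleman}, with $\lambda$ comparable to $e^{-\gamma t/2}$. By \eqref{centre} and Lemma \ref{linear},
$$W\le C\ell^{20},\qquad\vartheta\le C\ell^{19},\qquad h\le C\ell^{36}.$$
For large $\tau$ choose $t_\tau$ with $\ell(t_\tau)=1/\tau$, and let $\chi$ increase from $0$ to $1$ on $[t_\tau,t_\tau+1/\tau]$. Integrate Lemma \ref{carleman} over $\Sigma$. The left side vanishes by stationarity and Stokes' theorem. A cut-off near $0$ costs nothing in the limit, by the rapid decay of $\ell$ and Lemma \ref{linear}. We obtain
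\begin{equation}\label{carl}
\int\chi\lambda e^{2\tau(t-t_\tau)}W^2\le C\tau^2+C\tau^{-10}S^2,\qquad S=\sup_{t\ge t_\tau}e^{\tau(t-t_\tau)}\ell(t)^{23}<\infty .
\end{equation}

We show that $S\le C\tau$. If $S\ge1$, the supremum is nearly attained at some $t\ge t_\tau+20/\tau$. A bad pair which nearly attains $\ell(t)$ must have $t(y)\ge t_\tau+10/\tau$, $\rho\le1/\tau$ and $t-t(y)\le10/\tau$. Hence
$$e^{\tau(t(y)-t_\tau)}\rho^{23}\ge cS,\qquad\text{and so}\qquad\ell(t(y))\le C\rho .$$

Over $\Delta(y,2\rho)$ there is then a minimal graph within $C\rho^{36}$ of $M$. Since the pair is bad, \eqref{subh} and the mean value inequality show that the mean of $W^2$ over this disc is at least $c\rho^{40}$. The disc has area $\rho^2e^{-2t}$, up to a constant, and $\lambda e^{-2t}\ge\rho^3$. So the left side of \eqref{carl} is at least $cS^2$, and $S\le C\tau$.

Therefore $\ell(t)^{23}\le C\tau e^{-\tau(t-t_\tau)}$, which gives
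\begin{equation}\label{step}
t_{2\tau}\le t_\tau+C\tau^{-1}\log\tau .
\end{equation}
Summing over dyadic $\tau$ shows that $t_\tau$ is bounded. This contradicts $\ell>0$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
A subsequence converges to a stationary integral varifold $V$. Fix $y\in N$. As in \cite{Sh}, there is $r>0$ such that, for every $\sigma>0$, infinitely many $\Sigma_k$ are stable in $An(y,\sigma,r)$. Indeed, otherwise there would be $I+1$ disjoint annuli in all of which $\Sigma_k$ is eventually unstable. The area ratios are bounded by monotonicity. By Theorem \ref{estimate} and Lemma \ref{lifts}, $V$ satisfies the assumption of Theorem \ref{removal} at $y$.
\end{proof}

\section{Proof of Theorem \ref{minmax}}

We follow the replacement scheme of Pitts \cite{P}, see also \cite{CD}. Almost minimising varifolds are stationary and integral \cite[3.3, 3.13]{P}. Fix a point of $N$, take normal coordinates about it, and write $An(\sigma,r)$ for annuli centred there. Choose $r_0$ so small that $|x|^2$ is strictly convex on $B_{r_0}$ and $V$ is almost minimising in all $An(\sigma,r_0)$. Let $\mathcal V$ be the class of stationary varifolds in $N$ which have this last property and the same mass as $V$. Their area ratios are uniformly bounded.

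\paragraph{Claim 1: For $V'\in\mathcal V$ and compact $K\subset B_{r_0}\setminus\{0\}$, there is $V^*\in\mathcal V$ which equals $V'$ outside $K$ and is tame in $B_{\theta r}(y)$ whenever $B_r(y)\subset K$.}
Here $\theta>0$ is independent of $V'$ and $K$. We call $V^*$ a \emph{replacement}.

By a diagonal argument, take $T_i,\eps_i,\delta_i$ as in the definition, for annuli which exhaust $B_{r_0}\setminus\{0\}$. Minimise mass among the last terms of all allowed sequences starting from $T_i$ whose differences are supported in $K$. A flat limit of last terms can be appended to a sequence, so there is a minimiser $T_i^*$. It satisfies $\M(T_i)-\eps_i\le\M(T_i^*)\le\M(T_i)$. Concatenating sequences shows that it has the same almost minimising property as $T_i$. So a varifold limit defines $V^*\in\mathcal V$.

Moreover $T=T_i^*$ has least mass among the currents $T+S$, where $S$ is a cycle in $K$ of flat norm at most $\delta_i$. In particular it is locally area-minimising inside $K$, hence a branched minimal surface there. Theorem \ref{estimate} concerns immersions, so we must approximate $T$. We use the theorem of Moore \cite{Mo}, see also \cite{Ng}: for a dense set of metrics on $N$, closed minimal surfaces which are not multiple covers have no branch points.

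Let $B$ be a ball inside $K$ whose boundary is transverse to $T$ and misses its singular points. Close up $T|_B$ to a cycle $\hat T$ by attaching smooth surfaces in general position outside $\bar B$, and let $Z=\spt\hat T$. Choose smooth functions $\varphi,\varphi'\ge0$ with zero sets $Z$ and $Z\cup\bar B$. Fix small $\eta,\delta>0$. Let $g_n$ be a metric as in Moore's theorem such that $g_n-(1+\eta\varphi+n\varphi')g\to0$ smoothly. Let $S_n$ minimise $g_n$-mass among the cycles within flat distance $\delta$ of $\hat T$.

A flat limit $S$ of the $S_n$ is supported in $Z\cup\bar B$ and satisfies
$$\M(S)+\eta\int\varphi\,d\|S\|\le\M(\hat T).$$
The regular part of $Z$ has finitely many components. If $\delta$ is small, the constancy theorem therefore gives $S=\hat T$ outside $\bar B$. The minimality of $T$ now gives $\M(S)\ge\M(\hat T)$. So $\spt S\subset Z$, and by constancy again $S=\hat T$.

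Thus $S_n\to\hat T$ as currents and as varifolds, and for large $n$ the constraint is inactive. Then $S_n$ is locally area-minimising. By \cite{DSS} and the choice of $g_n$, it is a sum of closed oriented immersed minimal surfaces, and each of them is stable. On $B$ the metrics $g_n$ are close to $g$. Theorem \ref{estimate} applies to $S_n$, and Lemma \ref{lifts} passes tameness to $T$ and then to $V^*$. This proves the claim.

\medskip
Fix $0<s<s'<r_0$, and let $V^*$ be a replacement of $V$ in the closure of $An(s,s')$. By Sard's theorem and the coarea inequality we can choose $R\in(s,s')$ with the following property. Outside a closed $\mathcal H^1$-null subset $\Gamma_0$ of $\Gamma=\spt V^*\cap\partial B_R$, the support of $V^*$ is an embedded surface transverse to the sphere.

For $\sigma<s$ let $V_\sigma$ be a replacement of $V^*$ in the closure of $An(\sigma,R)$. The maximum principle gives $\spt V_\sigma\cap\partial B_R\subset\Gamma$. Fix $y_0\in\Gamma\setminus\Gamma_0$. Near $y_0$ we have $V^*=m|M|$ for a smooth minimal surface $M$.

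\paragraph{Claim 2: The tangent cone of $V_\sigma$ at $y_0$ is $m|T_{y_0}M|$.}
Let $\mathbf C$ be a tangent cone, obtained along radii $r_j$. Take replacements of $V_\sigma$ in the closures of $An(y_0,r_j,2r_j)$ and blow them up. The limit is stationary, agrees with $\mathbf C$ outside the closed annulus, and has the same mass in large balls. By monotonicity it is a cone, so it equals $\mathbf C$. By Lemma \ref{lifts} it is regular in the open annulus. Hence $\mathbf C$ is a sum of planes.

Outside $\bar B_R$ we have $V_\sigma=m|M|$. So any plane $P\ne T_{y_0}M$ in $\mathbf C$ is tangent to $\partial B_R$. Given such a plane, choose a function $\varphi$ supported near $y_0$, vanishing on $\Gamma$, with $d\varphi(y_0)|_P\ne0$. For small $\eps>0$ the function $|x|^2+\eps\varphi$ is strictly convex. By the maximum principle its maximum on $\spt V_\sigma\cap\bar B_R$ is attained on $\Gamma$, so it equals $R^2$. Blowing up gives $d\varphi(y_0)\le0$ on $P$, which is absurd.

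\paragraph{Claim 3: $V_\sigma=V^*$ near $y_0$.}
Dilate about $y_0$. By Claim 2 we may assume that on the unit ball the metric, $M$ and the sphere are as flat as we like, and that $|w|$ is as small as we like on $\spt V_\sigma$. Take coordinates $(y_1,y_2)$ on $M$ in which the inner side of $\Gamma$ is nearly $\{y_1<0\}$. On $\{|y|<\frac15\}$ put
$$f=y_1+2y_1^2-y_2^2 .$$
Lemma \ref{carleman} applies, with $r$ and $\lambda$ comparable to one and $h=0$. For a small fixed $c_0$, the inner part of $\{f\ge-c_0\}$ is relatively compact in this disc.

Let $t_\tau$ be the infimum of those $t\ge-c_0$ for which $|w|\le\tau^{-20}$ on $\spt V_\sigma\cap\{f\ge t\}$. Given $\tau_0$, we can arrange that $t_{\tau_0}=-c_0$. We prove \eqref{step} with a uniform constant. For large $\tau_0$ it gives $t_\tau\le-c_0/2$ for all $\tau$. So $w=0$ near $y_0$, and the claim follows from the constancy theorem.

We first show that $w$ vanishes linearly at $\Gamma$. Take $y\in\Gamma$ with $f(y)\ge t_\tau+C/\tau$, and dilate the ball of radius $1/\tau$ about $y$ to unit size. There $|w|\le\mu=\tau^{-19}$. An exterior disc barrier gives a function $\beta$ on $M$, bounded in $C^2$, with $\beta(y)=0$ and $\Delta_M\beta\le-1$, and positive on the rest of the closed inner side.

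On the inner part of $V_\sigma$, where $w\ne0$, we have
$$\Delta|w|\ge-C(|v|^2+|w|),\qquad\Delta(\beta\circ\pi)\le-1+C(|v|+|w|).$$
Together with \eqref{subh}, these show that $|w|+C'|w|^2-C'\mu\,\beta\circ\pi$ is strictly subharmonic there, for a large constant $C'$. It is non-positive on $\Gamma$ and on the boundary of the ball. Where $w=0$ it is non-positive as well. Hence $|w|\le C\mu|\pi-y|$.

Consider an inner point of $\{f\ge t_\tau+C/\tau\}$ at distance $d$ from the sphere. By Claim 1 and the bound just proved, Lemma \ref{linear} applies in a ball about it of radius comparable to $\min(d,1/\tau)$. This orients the inner part of $V_\sigma$ consistently and gives $\vartheta\le C\tau^{-19}$. By Claim 2 the degree of $\pi$ on the inner part is $m$.

Integrate Lemma \ref{carleman} over $V_\sigma$. We take $\chi$ to increase from $0$ to $1$ in a band of width $1/\tau$ at $f=t_\tau+C/\tau$, and cut it off laterally in the outer region, where $w=v=0$. The left side vanishes, for three reasons. First, $V_\sigma$ is stationary. Next, the first term of $\omega$ contributes $m\int_M\dv(\chi X)=0$. Finally, Stokes' theorem applies to the second term because $w$ vanishes linearly at $\Gamma$. Therefore
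$$\int\chi e^{2\tau(f-t_\tau)}|w|^2\le C\tau^2 .$$
By \eqref{subh} and the mean value inequality, $|w|\le C\tau^2e^{-\tau(f-t_\tau)}$ on $\{f\ge t_\tau+C/\tau\}$. This implies \eqref{step}.

\paragraph{Claim 4: The $V_\sigma$ define a regular varifold $V_0$ in $B_R\setminus\{0\}$, and $V=V_0$ in $B_s\setminus\{0\}$.}
Consider an irreducible component of $V_\sigma$ or of $V^*$ in $An(s,R)$. Suppose that its closure meets $\partial B_R$ only in $\Gamma_0$. As $\mathcal H^1(\Gamma_0)=0$ and the area ratios are bounded, a cut-off argument shows that it is stationary across the sphere. This violates the maximum principle. So it reaches $\Gamma\setminus\Gamma_0$, and by Claim 3 it occurs in both varifolds with the same multiplicity. Thus $V_\sigma=V^*$ in $An(s,R)$.

Let $\sigma<\sigma'<s$. By the maximum principle every irreducible component of $V_\sigma$ or $V_{\sigma'}$ in $An(\sigma',R)$ meets $An(s,R)$. So the two varifolds agree in $An(\sigma',R)$. This defines $V_0$, which is tame in $B_{\theta|y|/2}(y)$ for small $y$.

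Let $y\in\spt V\setminus\spt V_0$ with $0<\sigma=|y|<s$. Near $y$ the support of $V_\sigma$ lies in $\bar B_\sigma$, so $y\notin\spt V_\sigma$ by the maximum principle. As $V_\sigma=V$ in $B_\sigma$, the point $y$ is a local minimum of $|x|$ on $\spt V$. There are only countably many local minimum values. By Baire's theorem some relatively open piece of $\spt V$ then lies in a sphere, which the maximum principle forbids. Hence $\spt V\subset\spt V_0$ in $B_s\setminus\{0\}$.

At almost every point $y$ of $\spt V_0$, this set is an embedded surface transverse to $\partial B_{|y|}$. The constancy theorem, applied to $V_{|y|}$, shows that $V$ and $V_0$ have the same multiplicity there. This proves the claim.

\medskip
By Theorem \ref{removal}, $V$ is regular near the chosen point, which was arbitrary. \qed

\appendix

\section{Proof of Proposition \ref{liouville}}

Since $Q\ge0$, it is finite, and its polarisation satisfies the Cauchy-Schwarz inequality. Test it with a holomorphic pole of maximal order at a positive point $p$. Finiteness of $\int k_+|s|^2$ gives
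\begin{equation}\label{order}
|J_+-J_+(p)|=O(|x-x(p)|)\quad\text{near }p .
\end{equation}
We may forget a node, or a component without nodes, and $Q$ stays non-negative.

\paragraph{Claim 1: On each component $k_+\equiv0$ or $k_-\equiv0$.}
This is Micallef's theorem, but we need the following form of its proof, from \cite{LWZ}. Let $\mathcal A$ and $\mathcal B$ be the pull-backs of $\cO(1)$ by the holomorphic maps $J_-$ and $J_+$. Then $L=\mathcal A\otimes\mathcal B^{-1}$, and away from branch points $K_\cS=\mathcal A\otimes\mathcal B$. Project a unitary basis of $\C^2$ to the tautological bundle $\mathcal B^{-1}$. This gives $\xi=(\xi_1,\xi_2)$ with
$$|\xi|=1,\quad\langle\nabla\xi,\xi\rangle=0,\quad D\xi=0,\quad|\Db\xi|^2=2k_+,\quad-D\Db\xi=2k_+\xi .$$
Let $h$ be a section of $\mathcal A$, smooth at the negative points, for which $h\xi_1$ and $h\xi_2$ are admissible. By \eqref{order} this allows poles of the full order at positive points. Then
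\begin{equation}\label{spin}
Q(h\xi_1)+Q(h\xi_2)=\int|\Db h|^2 .
\end{equation}

Suppose now that $h$ is meromorphic instead of compactly supported, and that $\int|\nabla\chi_n|^2|h|^2\to0$ for some cut-offs $\chi_n\to1$. Then \eqref{spin} and the Cauchy-Schwarz inequality give $Q(h\xi_i,\cdot)=0$. Since $(-D\Db-2k_+)(h\xi)=-Dh\,\Db\xi$, it follows that
\begin{equation}\label{rigid}
k_+|Dh|^2\equiv0 .
\end{equation}
Apply this, with logarithmic cut-offs, to the two standard holomorphic sections of $\mathcal A$. The result is $k_+k_-\equiv0$, which proves the claim.

\paragraph{A reduction.}
Consider a component with $k_+\equiv0$ and no negative marked points, which carries exactly one end of the positive node. There $L=K_\cS$ and $Q=\int|\Db s|^2$. By \eqref{stokes}, the annihilator of the range of $\Db$ consists of holomorphic functions in $L^2$. These tend to zero at infinity by the mean value inequality, so they vanish. Thus any pole at the node extends over the component at arbitrarily small cost. We may therefore replace the component by its tangent plane at the node, and keep $Q\ge0$.

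\paragraph{Notation.}
In Claims 2 and 3 we assume that $k_-\equiv0$ on all components, and that we are in one of two situations:
\begin{itemize}
\item[(a)] $\cS$ consists of the components through one positive branch point or node, and has no other node;
\item[(b)] $\cS$ consists of one component and those attached to it by the nodes, and all of them are planar.
\end{itemize}
On each component let $z$ be the orthogonal projection to the tangent plane at the distinguished point in case (a), or to the plane itself in case (b). It is a holomorphic function, and we add constants so that it agrees at the two ends of each node.

Trivialise $\mathcal A$ by parallel unit sections. Then $h$ is a function, $L$ is the tangent bundle, and a $(1,0)$-form $f$ gives a section $\bar f$ of $L$. Choose the basis of $\C^2$ on each component so that $\xi_1$ is the tangential part of the unit vector along $z$. We can choose the phases so that the conditions at the nodes, for $h\xi_1$ and $\bar f$ respectively, read
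$$\sum\Res h\,dz=0,\qquad\sum\Res f=0 .$$
This is automatic for a node with both ends on one component. It is also automatic if both nodes join the same two components, since these then lie in one plane.

Call a function \emph{regular at the negative points} if it is holomorphic there and takes equal values at the two ends of the negative node. Let $\mathcal U$ be the space of meromorphic functions $H$ which are regular at the negative points, have only admissible poles at positive points, and satisfy $\int_{|x|>R}|H|^2|x|^{-2}<\infty$ for large $R$. The argument of Claim 1 applies to them. So $Q(H\xi_1,\cdot)=0$, and \eqref{rigid} holds.

\paragraph{Claim 2: For $h$ as in \eqref{spin} there is $v\in L^2$ such that $\partial h(\xi_1)-v$ is holomorphic off the positive points and regular at the negative points.}
Let $\bar f$ be admissible and smooth at the positive points. Then $Q(\bar f)=\int|\Db f|^2$, so $|Q(h\xi_1,\bar f)|\le\|\Db h\|\,\|\Db f\|$. By the Riesz theorem this functional is the pairing of $\Db f$ with an $L^2$ function. If $f$ vanishes near the positive points, the functional also equals $\int Dh\,\xi_1\Db f$. With a suitable normalisation of $v$, we get
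$$\int(\partial h(\xi_1)-v)\,df=0\quad\text{for such }f .$$

So $\partial h(\xi_1)-v$ is holomorphic away from the marked points. Now let $f$ be holomorphic near a negative point, or have simple poles with opposite residues at the negative node. This gives the regularity.

The same proof works for $h=\chi H$, where $H\in\mathcal U$ and $\chi$ is bounded and holomorphic outside a compact set. For $h=H$ it gives $v=0$.

\paragraph{Claim 3: At each positive point in case (b), and at the distinguished one in case (a), all model poles occur in $\mathcal U$.}
Normalise $z=0$ at the point. The model poles are $\varphi=z^{-l/m}$, $0<l<m$, at a point of multiplicity $m$. At a node they are also $\varphi=c_i/z$ on the two branches, with $m_1c_1+m_2c_2=0$.

Apply Claim 2 to a cut-off $h$ of $\varphi$. By \eqref{order}, $\partial h(\xi_1)=\varphi'(z)(1+O(|z|^2))$ near the point. So $\partial h(\xi_1)-v-\varphi'$ is holomorphic in a punctured neighbourhood and lies in $L^2$. It therefore has a pole of order less than one in $z$. At the other positive points $\partial h(\xi_1)-v$ is itself in $L^2$. It follows that
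$$H=z\big(\partial h(\xi_1)-v\big)\in\mathcal U,\qquad H=z\varphi'+o(1)\ \text{ at the point}.$$
Here $z\varphi'$ is a non-zero multiple of $\varphi$. In case (b), $H$ also vanishes at all other points over $z=0$.

\paragraph{Claim 4: A component with $k_+\not\equiv0$ has no positive point.}
Suppose that it has a positive branch point. Then Claim 3 gives a non-constant $H\in\mathcal U$, contrary to \eqref{rigid}. By symmetry, a component with $k_-\not\equiv0$ has no negative branch point.

Suppose next that it carries an end of the positive node, and forget the negative node. If $k_-\not\equiv0$ at the other end, the reduction replaces that component by a plane. We are then in case (a), and we reach the same contradiction.

\paragraph{Conclusion.}
Suppose that a component $\cS_0$ is both positive and negative. By Claims 1 and 4 it is planar, and it has marked points of both signs. Discard the components not attached to it by a node. By Claim 4 and the reduction, we may assume that we are in case (b). Then $z:\cS\to\C$ is a branched cover of finite degree $d$.

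For $z_0$ not under a marked point, let $\mathcal U(z_0)\subset\C^d$ be the space of values of $\mathcal U$ on the fibre. We show that $H'(z_0)\in\mathcal U(z_0)$ for $H\in\mathcal U$.

Let $\chi(z)$ be smooth, zero near $z_0$, and equal to $(z-z_0)^{-1}$ outside a small disc. Apply Claim 2 to $\chi H$, obtaining $v$, and also to $H$. The function
$$h_0=\partial_z(\chi H)-v-\frac{H'}{z-z_0}$$
is meromorphic and regular at the negative points. Outside the small disc it equals $-H(z-z_0)^{-2}-v$. Thus $-(z-z_0)h_0$ belongs to $\mathcal U$, and its value over $z_0$ is $H'(z_0)$.

Off a discrete set the spaces $\mathcal U(z)$ have maximal dimension and form a holomorphic bundle. By what we have just shown, they are locally constant there. They therefore extend to a bundle $\mathcal E$ which is invariant under continuation of the sheets.

Approach a positive point along a ray and use Claim 3. At a point of multiplicity $m$, the models $z^{-l/m}$ show that $\mathcal E$ contains all vectors of sum zero supported on its $m$ sheets. Using also the models at the node, we find that $\mathcal E$ contains $e_a-e_b$ whenever the sheets $a\ne b$ meet at a positive point or node. By continuation along $\cS_0$, every sheet $a$ of $\cS_0$ has some $b\ne a$ with $e_a-e_b\in\mathcal E$.

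Exchanging the signs gives a space $\mathcal U'$ and a bundle $\mathcal E'$, and some $b'\ne a$ with $e_a-e_{b'}\in\mathcal E'$.

Let $H\in\mathcal U$ and $F\in\mathcal U'$. The form $HF\,dz$ is holomorphic, apart from simple poles with opposite residues at the nodes. So the sum of $HF$ over the sheets is an entire function. Its product with $|z|^{-2}$ is integrable at infinity, so it vanishes. Hence $\mathcal E$ and $\mathcal E'$ annihilate each other. But $(e_a-e_b)\cdot(e_a-e_{b'})\ge1$, a contradiction. \qed

\section{Proof of Lemma \ref{carleman}}

Dilate so that $r=1$ at the point in question, and put $\kappa=\lambda/2\tau$. Use the orthonormal frame of $M$ with $n_1=\nabla f$. Let
$$G=\mathrm{Id}-\sum_ih_i\otimes h_i,\qquad p=\sum_i\langle h_i,n_1\rangle v_i .$$
Then $G\ge0$ and $\operatorname{tr}G=|v|^2$. The vector $p$ is the normal part of the projection of $n_1$ to $T$, so $|p|^2\le G_{11}$. By \eqref{angles}, $1-j=\frac12|v|^2+O(\vartheta^2|v|^2)$. In particular $T$ is within $C|v|$ of the oriented plane $TM$.

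Write $\approx$ for equality up to $e^{2\tau f}$ times a bounded multiple of
$$\mathcal R=Wh+\lambda W^2+\tau^{-1}\lambda W|v|+\tau^2W(W^2+|v|^2)+\vartheta^2|v|^2 .$$

The trace on $T$ of the Hessian of $\frac12|w|^2$ is $|v|^2-\langle H_M,w\rangle+O(\lambda W^2+W^3+W|v|^2)$. Hence
\begin{equation}\label{one}
\dv_T\big(\tfrac12e^{2\tau f}\nabla|w|^2\big)\approx e^{2\tau f}\big(G_{11}+G_{22}+2\tau\langle w,p\rangle\big).
\end{equation}
We have $\dv X'=2\tau^2(1+\kappa)e^{2\tau f}$, and $h_2$ differs from the rotation of $h_1$ by $O(|v|^2)$. Hence
\begin{equation}\label{two}
d\big(|w|^2\pi^*\iota_{X'}\vol_M\big)(T)\approx e^{2\tau f}\big(2(1+\kappa)\tau^2W^2+2\tau\langle w,p\rangle\big).
\end{equation}

It remains to expand $F=d(\pi^*\iota_X\vol_M)(T)-\dv_TX^{\rm hor}$ in $w$ and $v$. Note that $\tau|X|+|\nabla X|\le Ce^{2\tau f}$.
\begin{itemize}
\item At $w=0$ we have exactly $F=\langle G,\nabla X\rangle-(1-j)\dv X$.
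\item On horizontal planes the area element is $1-\langle H_M,w\rangle+O(|w|^2)$ times $\pi^*\vol_M$. So the term linear in $w$ is $\dv_M(\langle H_M,w\rangle X)$, with $w$ held parallel. This is $O(e^{2\tau f}Wh)$.
\item The terms quadratic in $w$ have coefficients bounded by $|A_M|^2+|\nabla A_M|^2+|Rm|+|\nabla Rm|$ times $|X|+|\nabla X|$.
\item The terms bilinear in $w$ and $v$ come from the curvature of the normal connection, and are $O(\lambda|X|W|v|)$.
\end{itemize}
The remaining terms are $O(e^{2\tau f}W(W^2+|v|^2))$. A direct computation gives
$$\nabla_1X_1-\nabla_2X_2=2(1-\kappa)e^{2\tau f},\qquad\nabla_1X_2+\nabla_2X_1=0 .$$
Therefore
\begin{equation}\label{three}
F\approx e^{2\tau f}(1-\kappa)(G_{11}-G_{22}).
\end{equation}

The sum of \eqref{one}, \eqref{two} and \eqref{three} is $e^{2\tau f}$ times
$$(2-\kappa)G_{11}+\kappa G_{22}+4\tau\langle w,p\rangle+2(1+\kappa)\tau^2W^2 .$$
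Since $|p|^2\le G_{11}$ and $(2-\kappa)(2+2\kappa)-4=2\kappa(1-\kappa)$, this is at least $c\kappa(|v|^2+\tau^2W^2)$. For large $\tau$ and $W+\vartheta\le\lambda\tau^{-4}$, it absorbs every term of $\mathcal R$ except $Wh$.

Finally consider the terms containing $\nabla\chi$. The two which involve $X$ cancel up to $O(|\nabla\chi||X|(W+|v|^2))$. The others are $O(\tau^2e^{2\tau f}W)$. \qed

\end{document}
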